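\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=2.6cm]{geometry}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ii}{\sqrt{-1}}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{leftmargin=*,label=\textnormal{(\roman*)}}
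\numberwithin{equation}{section}

\begin{document}
\title[Non-collapsed singularities of the K\"ahler-Ricci flow]{Non-collapsed finite time singularities of the K\"ahler-Ricci flow are of Type I in dimension three, but not in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-collapsed finite time singularity of the K\"ahler-Ricci flow on a compact K\"ahler threefold is of Type I, and that this fails in every complex dimension $n\geq4$. In all dimensions, and for arbitrary initial metrics, we show that tangent flows along a locally toric fiber are smooth, and that the contraction of a smooth blowup is of Type I.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $(M,(g_t)_{t\in[0,T)})$ be a maximal solution of the K\"ahler-Ricci flow $\partial_tg_t=-\Ric_{g_t}$ on a compact K\"ahler manifold of complex dimension $n$, with $T<\infty$. Its singularity is of \emph{Type I} if $(T-t)|\Rm_{g_t}|$ is bounded, and of \emph{Type II} if not. It is \emph{non-collapsed} if $\liminf_{t\to T}\operatorname{vol}_{g_t}(M)>0$.

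Conlon-Hallgren-Ma \cite{CHM} proved that non-collapsed singularities on surfaces are of Type I. Collapsed singularities on surfaces were then treated by Cifarelli-Conlon-Hallgren-Zhang \cite{CCHZ} and by Xu-Zhang \cite{XZ2}. From dimension three on, Type II singularities occur on Fano manifolds \cite{LTZ,MT}, where the volume tends to zero. For $n\geq3$, Type I bounds have been obtained under symmetry assumptions on the initial metric \cite{So,JST,FT}, and for collapsing Fano bundles with K\"ahler-Einstein fibers \cite{JS0}. Other work takes the Type I bound as a hypothesis \cite{XZ1,CHL}.

Two recent results hold in all dimensions, and this article depends on both. Jian-Song \cite{JS1,JS2} proved a Type I bound for the \emph{scalar} curvature. Hallgren-Zhang \cite{HZ} proved that tangent flows are log terminal quasi-projective varieties. These results leave open whether the variety is smooth. Sun-Zhang \cite{SZ} conjecture that it is determined by the local complex geometry of $M$; see also \cite[Conjecture 1.3]{JS2}.

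\subsection{Main results}
We determine the dimensions in which the theorem of \cite{CHM} holds.

\begin{mtheorem}\label{thmA}
Let $(M,(g_t)_{t\in[0,T)})$ be a K\"ahler-Ricci flow on a compact K\"ahler threefold with first singular time $T<\infty$. If the singularity is non-collapsed, then
$$\sup_{M\times[0,T)}(T-t)|\Rm_{g_t}|_{g_t}<\infty.$$
\end{mtheorem}

\begin{mtheorem}\label{thmB}
For every $n\geq4$, there is a projective manifold of dimension $n$ carrying a K\"ahler-Ricci flow with a non-collapsed finite time singularity of Type II.
\end{mtheorem}

Thus neither the dimension in Theorem \ref{thmA} nor, by \cite{MT}, the non-collapsing can be relaxed. One family of examples decides both theorems. For $n\geq3$, let
$$Z_n^c:=\operatorname{Bl}_0\{z_1^2+\dots+z_n^2+cw^3=0\}\subseteq\operatorname{Bl}_0\C^{n+1},\qquad Z_n:=Z_n^1.$$
The variety $Z_n$ is smooth and $Z_n^0$ is singular. When the flow contracts the exceptional divisor of $Z_3$, we show that every tangent flow there is biholomorphic to $Z_3$. When it contracts that of $Z_4$, every tangent flow there is biholomorphic to $Z_4^0$.

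The limiting K\"ahler class defines a contraction $\pi:M\to Y$ (Theorem \ref{inputs}). A \emph{toric model} is a smooth toric variety $Z$ with a projective toric morphism, with connected fibers, onto an affine toric variety with a fixed point, such that $-K_Z$ is relatively ample. A \emph{model} is a toric model or one of $Z_3$, $Z_4$. Its \emph{central fiber} is the fiber over the fixed point. A fiber $F$ of $\pi$, or a point of $F$, \emph{has germ} $Z$ if a neighborhood of $F$ is biholomorphic to a neighborhood of the central fiber of $Z$. The germ $\C^n$ is called \emph{trivial}.

\begin{mtheorem}\label{thmC}
Consider a K\"ahler-Ricci flow with a finite time singularity on a compact K\"ahler manifold of any dimension.
\begin{enumerate}
\item If a fiber $F$ has germ $Z$, where $Z$ is a toric model or $Z_3$, then every tangent flow based at a point of $F$ is a smooth shrinker biholomorphic to $Z$.
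\item Suppose that $\pi$ is bimeromorphic, and that every non-trivial germ has the form $Z'\times\C^d$, where $Z'$ is a toric model whose contraction is an isomorphism off the central fiber. Then the singularity is of Type I.
\end{enumerate}
\end{mtheorem}

No symmetry of the metric is assumed. Part (ii) covers the inverse of the blowup of any smooth submanifold, as well as standard flipping contractions. For the germ $\cO_{\PP^{n-1}}(-k)$, $0<k<n$, it combines with \cite[Theorem E]{CDS} to identify the tangent flow with the shrinker of Feldman-Ilmanen-Knopf \cite{FIK}. Since the germ $Z_3$ does occur (see the proof of Theorem \ref{thmB}), part (i) also produces a complete shrinker on $Z_3$. We do not prove the conjecture of Sun-Zhang for general germs.

\subsection{Outline of proof}
Section 2 collects the results that we quote. In Section 3 we prove a Matsushima theorem and a Futaki identity on singular limit shrinkers. For smooth shrinkers, results of this kind are proved in \cite{SZ,CE,EZ}.

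In Section 4 we filter the germs of pluri-anticanonical sections along a fiber by their rate of decay under the flow. We show that the associated graded ring degenerates to the anticanonical ring of the tangent flow. This adapts the method of Donaldson-Sun \cite{DS} and Chen-Sun-Wang \cite{CSW}. The Ricci potential is only defined up to a pluriharmonic function, an issue also central to \cite{JS1}, and we remove this ambiguity by dividing by a holomorphic function.

In Section 5 we show that the symmetries of the germ preserve the filtration. A slice argument, as in \cite{Do,DS}, then transfers them to the tangent flow, even though the metrics have no symmetry. This identifies the limit in the toric case. For $Z_n$ it leaves the two candidates $Z_n$ and $Z_n^0$, and moment identities exclude one of them. A similar change of behavior with the dimension is known for Ricci-flat cone metrics on $A_k$ singularities \cite{GMSY,LS}.

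In Section 6 we list the germs that occur on threefolds, and pass from smooth tangent flows to a uniform curvature bound.

\section{Preliminaries}

\subsection{Based flows}
From now on the singular time is $t=0$, the compact flow is called $\widetilde M$, and $n\geq2$. We write $\Delta=\operatorname{tr}_\omega\ii\partial\bar\partial$, $R=\operatorname{tr}_\omega\Ric$, $\square=\partial_t-\Delta$ and $dg=\omega^n/n!$. A \emph{dilation} of $(g_t)$ is a flow $(\tau^{-1}g_{\tau t})$ with $\tau\leq1$.

\begin{theorem}\label{inputs}
\begin{enumerate}
\item \textnormal{(\cite[Theorem 1.4]{HX}; \cite[Theorem 1.3]{Ho} for non-collapsed threefolds.)} There is a holomorphic map $\pi:\widetilde M\to Y$ with connected fibers onto a normal compact K\"ahler space such that $[\omega_t]=\pi^*[\omega_Y]+2\pi|t|c_1(\widetilde M)$, where $\omega_Y$ is a K\"ahler form.
\item \textnormal{(\cite[Theorem 1.1 and Proposition 2.1]{JS1}.)} We have $|R|\leq C/|t|$ and $\pi^*\omega_Y\leq C\omega_t$.
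\end{enumerate}
\end{theorem}

In particular $-K_{\widetilde M}$ is $\pi$-ample, and $\pi$ is bimeromorphic if the flow is non-collapsed.

\begin{definition}
A \emph{based flow} $(M,(g_t),x,\nu)$ is a flow together with a point $x$ and a conjugate heat flow $d\nu_t=(2\pi|t|)^{-n}e^{-f_t}dg_t$, obtained in one of two ways.
\begin{enumerate}
\item $M$ is a dilation of $\widetilde M$, and $\nu$ is a limit of conjugate heat kernels based at $(x,t_j)$, $t_j\nearrow0$.
\item It is a smooth pointed limit of flows as in (i), and $(M,(g_t))$ is either a dilation of $\widetilde M$ or the self-similar flow of a smooth complete shrinker. For a shrinker, $\pi$ denotes its Fano fibration over an affine variety \cite{SZ}.
\end{enumerate}
We let $F$ be the fiber of $\pi$ through $x$. The Nash entropy $\cN(\tau)=\int f_{-\tau}\,d\nu_{-\tau}-n\leq0$ is bounded below and non-increasing, and we set $\Theta:=\lim_{\tau\to0}\cN(\tau)$.
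\end{definition}

The Nash entropy at a fixed scale is continuous under the limits considered here \cite{Ba3}. The next lemma is used only at times well inside the interval of existence.

\begin{lemma}\label{basic}
The following hold for all based flows, with uniform constants $C$ and $D$.
\begin{enumerate}
\item The metrics $g_t/|t|$ have bounded scalar curvature and bounded Sobolev constant. Their unit balls have volume bounded above and below, and on them $\int r_{\Rm}^{-p}\leq C_p$ for $p<4$, where $r_{\Rm}$ is the curvature scale.
\item For $t\leq t'<0$ we have $d_t\leq d_{t'}+D\sqrt{|t|}$. Also $\int d_t^2(x,\cdot)\,d\nu_t\leq C|t|$ and $f_t\geq d_t^2(x,\cdot)/(C|t|)-C$.
\item For each $\rho$ there is $\eta\geq0$ on $M\times[-2,0)$, supported in $B_{-2}(x,\rho+C)$, with $\eta\geq1$ on $B_{-2}(x,\rho)$, $|\nabla\eta|\leq1$, and $\square\eta=0$ where $\eta>0$.
\item For each $\rho$, the balls $B_t(x,\rho\sqrt{|t|})$ lie in any given neighborhood of $F$ once $|t|$ is small.
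\item There are a weakly pseudoconvex open set $U\supseteq F$, which is the preimage of a Stein space, and functions $u_t$ on $U$ with
$$\ii\partial\bar\partial u_t=\omega_t-|t|\Ric_{\omega_t},\qquad\partial_tu=-|t|R,\qquad\square u=-n.$$
For a shrinker flow $U=M$. For a dilation of $\widetilde M$ by $\tau^{-1}$, $U$ contains $B_t(x,c\tau^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i)--(iii) pass to smooth limits, so for these we take $M$ compact. Part (i) follows from Theorem \ref{inputs}(ii) and \cite{Ye,Ba18}.

By \cite[Lemma 4.1]{JS2}, the conjugate heat kernels satisfy
\begin{equation}\label{moment}
\int d_t^2(z,\cdot)\,d\nu_{z,t';t}\leq C(t'-t).
\end{equation}
Together with the monotonicity of the $W_1$-distance and the Gaussian upper bound \cite[Lemma 2.7 and Theorem 7.2]{Ba1}, this gives (ii).

For (iii), solve the heat equation with data $(\rho+C_1-d_{-2}(x,\cdot))_+$ at time $-2$. The solution stays $1$-Lipschitz, and by \eqref{moment} it stays within a fixed constant $C_2$ of its initial data. Take $C_1=2C_2+1$, subtract $C_2$, and take the positive part.

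On $\widetilde M$, part (iv) follows from Theorem \ref{inputs}(ii). On a shrinker flow, let $H$ be a holomorphic function. Then $\eta^2|\partial H|^2+C|H|^2$ is a subsolution where $\eta>0$, so $|\partial H|_{g_t}$ is locally bounded as $t\to0$. By (ii) the balls stay in a compact set, and (iv) follows.

For (v), the form $\omega_t-|t|\Ric_{\omega_t}$ represents $\pi^*[\omega_Y]$. It therefore has a potential over any small Stein open subset of $Y$. On a shrinker, use a multiple of the soliton potential. Choose the potential at one time and integrate $\partial_tu=-|t|R$.
\end{proof}

\subsection{Limit shrinkers}
A sequence of based flows $M_i$ is \emph{pinched} if their lifetimes tend to infinity and $\cN_i(\tau)-\Theta_i\to0$ for every $\tau$. Dilations of a single based flow by factors tending to infinity form a pinched sequence, whose limits are its \emph{tangent flows}. Arbitrary dilations of the members of a pinched sequence again form a pinched sequence.

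\begin{theorem}\label{limit}
A pinched sequence subconverges to the self-similar flow of a singular shrinker $(X,g,J,f)$, with $\Ric+\ii\partial\bar\partial f=\omega$ on $X_{\reg}$. The convergence is pointed Gromov-Hausdorff at each time and smooth on $X_{\reg}\times(-\infty,0)$, and Lemma \ref{basic}\textnormal{(i)} holds on $X$. The entropies converge to a constant $\cN(X)$, which vanishes only for Euclidean space. Moreover:
\begin{enumerate}
\item $X$ is a simply connected, normal, log terminal quasi-projective variety with smooth locus $X_{\reg}$, and $\omega$ has locally bounded potentials.
\item There is a projective morphism with connected fibers from $X$ onto an affine variety, for which $-K_X$ is relatively ample.
\item $J\nabla f$ generates a compact torus $\mathbb T$ of isometries, whose complexification acts algebraically. The field $\xi:=\nabla^{1,0}f$ has positive weights on non-constant homogeneous holomorphic functions.
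\end{enumerate}
\end{theorem}

By a diagonal argument, $X$ is an $\mathbb F$-limit of compact flows with constant Nash entropy. The first part of the theorem is thus contained in \cite{Ba2,Ba3,HJ}. The convergence is Gromov-Hausdorff because of Lemma \ref{basic}(i)--(ii); see \cite{Ba18} and \cite[Theorem 1.3]{JS2}. Statements (i)--(iii) are \cite[Theorems A, B and C]{HZ}. We call such an $X$ a \emph{limit shrinker}. Log terminal singularities have finite regional fundamental groups \cite{Br}, so
\begin{equation}\label{b1}
H^1(X_{\reg},\mathbb R)=H^1(X,\mathbb R)=0.
\end{equation}

Let $\Phi_s$ be the flow of $\frac12\nabla f$, so that $g_t=|t|\Phi_{-\log|t|}^*g$. The soliton identities are $R+\Delta f=n$ and $R+|\partial f|^2=f-\cN(X)$. Since $R$ is bounded,
\begin{equation}\label{growth}
\tfrac{d}{ds}f\circ\Phi_s=f\circ\Phi_s+O(1),\qquad\Phi_s^*dg\leq e^{Cs}dg\quad(s\geq0).
\end{equation}
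In particular $X$ has polynomial volume growth.

A holomorphic tensor $\sigma$ has \emph{weight} $\lambda$ if $\cL_\xi\sigma=\lambda\sigma$. Let $\cA_{k,\lambda}(X)$ be the space of holomorphic sections of $-kK_{X_\reg}$ of weight $\lambda$, and put
$$\cA_k(X)=\bigoplus_\lambda\cA_{k,\lambda}(X),\qquad\cA(X)=\bigoplus_{k\geq0}\cA_k(X).$$
By Theorem \ref{limit}, $\cA(X)$ is a finitely generated domain of dimension $n+1$, and $X=\operatorname{Proj}\cA(X)$. For $\kappa$ large, the \emph{degree} $\lambda+\kappa k$ is positive on non-constant homogeneous elements. Hence the part $\cA(X)_{\leq\Lambda}$ of degree at most $\Lambda$ is finite dimensional.

The metric $h=e^{-f}\det g$ on $-K_X$ has curvature $\omega$. It is locally bounded by Theorem \ref{limit}(i). For a holomorphic vector field $V$, put $\theta_V:=-\dv_fV=V(f)-\dv V$. Then $V=\nabla^{1,0}\theta_V$ and $\theta_\xi=f-n-\cN(X)$. For $\sigma\in\cA_{k,\lambda}(X)$ we have
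\begin{equation}\label{flow}
\tfrac{d}{ds}\log|\sigma|^2_h\circ\Phi_s=\lambda-k\,\theta_\xi\circ\Phi_s.
\end{equation}
With \eqref{growth}, this shows that $|\sigma|_g$ has polynomial growth.

\section{Vector fields on limit shrinkers}

In this section $X$ is a limit shrinker, $d\nu=(2\pi)^{-n}e^{-f}dg$, and $\Delta_f=\Delta-\frac12\nabla_{\nabla f}$. By Lemma \ref{basic}(i), there are cutoffs $\chi$, vanishing near the singular set and increasing to $1$, with $\nabla\chi\to0$ in $L^p_{\rm loc}$ for $p<4$. We use these to integrate by parts.

\begin{lemma}\label{moser}
Let $\phi\geq0$ be locally Lipschitz on $X_\reg$ with $\Delta_f\phi\geq-c\phi$. If the integral of $\phi^3$ over balls with a fixed center is finite and grows polynomially, then $\phi$ is locally bounded on $X$ and has polynomial growth.
\end{lemma}

\begin{proof}
Test the inequality with $\chi^2\phi^{1/4}\min(\phi,N)^{p}$ times a cutoff. For fixed $N$, the error due to $\chi$ is at most a multiple of
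$$\int|\nabla\chi|^2\phi^{5/4}\leq\|\nabla\chi\|^2_{24/7}\|\phi\|_3^{5/4}\to0.$$
So Moser iteration applies across the singular set. Run it on balls of radius comparable to $(1+|f|)^{-1/2}$, on which $f$ has bounded oscillation.
\end{proof}

\begin{prop}\label{matsushima}
Let $V\neq0$ be a holomorphic vector field of weight $\delta$ on $X_\reg$. Then $V$ and $\theta_V$ have polynomial growth, and the following hold.
\begin{enumerate}
\item If $\delta<0$, then $V(H)$ is a non-zero constant for some $H\in\cA_{0,-\delta}(X)$.
\item If $\delta=0$, then $V=V_1+\ii V_2$, where $V_1,V_2$ are holomorphic of weight zero and $\theta_{V_1},\theta_{V_2}$ are real.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K=\{f\leq a\}$, with $a$ so large that $\Phi_s(K)\supseteq\{f\leq e^s\}$. The field $V$ lifts to a functorial resolution of $X$, on which we fix a K\"ahler form $\hat\omega$. As $X$ is log terminal and $h$ is locally bounded, $dg/\hat\omega^n\in L^p_{\rm loc}$ for some $p>1$. The form $\Phi_s^*\omega$ is the curvature of $\Phi_s^*h$, and $|\log(\Phi_s^*h/h)|\leq Ce^s$ near $K$. The Chern-Levine-Nirenberg inequality therefore gives
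$$\int_K|V|^2_{\Phi_s^*\omega}\,\hat\omega^n\leq Ce^s.$$
Since $\Phi_s^*V=e^{\delta s/2}V$, H\"older's inequality and \eqref{growth} yield $\int_{\Phi_s(K)}|V|^{3\epsilon}dg\leq Ce^{Cs}$ for small $\epsilon>0$. Along any K\"ahler-Ricci flow $\square\log|V|^2\leq0$. By self-similarity this reads $\Delta_f\log|V|^2\geq-(1+\delta)$. Lemma \ref{moser}, applied to $\max(|V|^\epsilon,1)$, shows that $V$ has polynomial growth.

Write $\theta=\theta_V$ and $\mathcal D=-\dv_f\nabla^{1,0}=-\Delta+\bar\xi$. Then $\mathcal D\theta=\theta$. Because $J\nabla f$ preserves $\nu$, we have $(\xi-\bar\xi)\theta=\delta\theta$, and hence
$$\mathcal D\bar\theta=(1+\delta)\bar\theta,\qquad\Delta_f\theta=-(1+\tfrac\delta2)\theta.$$
Interior estimates bound $|\theta|$ by a polynomial times $1+r_{\Rm}^{-1}$. As $r_{\Rm}^{-1}\in L^3$ uniformly on unit balls, Lemma \ref{moser} shows that $\theta$ has polynomial growth. The same two steps apply to $|\nabla\theta|$, which is a subsolution by Bochner's formula. Caccioppoli's inequality then gives $\nabla^2\theta\in L^2(\nu)$. This justifies the integrated Bochner formula \cite{Fu}
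$$\int|\bar\partial\nabla^{1,0}\bar\theta|^2d\nu=\delta\int|\bar\partial\bar\theta|^2d\nu.$$
If $\delta<0$, then $H=\bar\theta$ is holomorphic of weight $-\delta$. The function $V(H)=|V|^2$ is holomorphic and real, so it is a non-zero constant. If $\delta=0$, then $\nabla^{1,0}\bar\theta$ is holomorphic. Take $V_1$ and $V_2$ to be the $(1,0)$-gradients of the real and imaginary parts of $\theta$.
\end{proof}

Give $\cA_k(X)$ the inner product $\int\langle\cdot,\cdot\rangle_he^{-f}dg$. For $V$ of weight zero, integration by parts gives
\begin{equation}\label{toeplitz}
\int\langle\cL_V\sigma,\sigma'\rangle_he^{-f}dg=(k+1)\int\theta_V\langle\sigma,\sigma'\rangle_he^{-f}dg.
\end{equation}
So $\cL_V$ is Hermitian when $\theta_V$ is real. In that case $\ii(V-\bar V)$ is a Killing field preserving $f$.

\begin{lemma}\label{derivations}
A derivation of $\cA(X)$ that preserves $k$ and shifts weights by $\delta\leq0$ equals $\cL_V+ck$. Here $V$ is a holomorphic vector field of weight $\delta$, and $c$ is a constant that vanishes if $\delta<0$. The derivations with $\delta=0$ form a Lie algebra closed under adjoints.
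\end{lemma}

\begin{proof}
The derivation acts on the local rings of $\operatorname{Proj}\cA(X)$, so it defines a vector field $V$. After subtracting $\cL_V$, what remains is multiplication by $k$ times a holomorphic function of weight $\delta$. Such a function is constant, and is zero if $\delta<0$. The last claim follows from Proposition \ref{matsushima}(ii) and \eqref{toeplitz}.
\end{proof}

Let $(\sigma_j)$ be an orthonormal basis of $\cA_k(X)$ with weights $\lambda_j$. For an operator $B$ preserving weights, set
$$\langle B\rangle_k=k^{-n}\sum_\lambda e^{-\lambda/k}\operatorname{tr}\big(B|_{\cA_{k,\lambda}(X)}\big),\qquad b_k=k^{-n}\sum_je^{-\lambda_j/k}|\sigma_j|_h^2e^{-f}.$$

\begin{prop}\label{futaki}
The measures $b_k\,dg$ converge to $e^{n+\cN(X)}d\nu$ against functions of polynomial growth. In particular, for every holomorphic vector field $V$ of weight zero,
\begin{equation}\label{fut}
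\lim_{k\to\infty}\langle1\rangle_k=e^{n+\cN(X)},\qquad\lim_{k\to\infty}\langle k^{-1}\cL_V\rangle_k=0.
\end{equation}
\end{prop}

\begin{proof}
Decomposing under $\mathbb T$ shows that $(\sigma_j)$ is a Hilbert basis of the space of all $L^2$ holomorphic sections. Let $\beta_k=k^{-n}\sum|\sigma_j|^2_he^{-f}$. The trace of the curvature of $h^ke^{-f}$ is $O(k)$, so Moser iteration at scale $k^{-1/2}$ gives $\beta_k\leq C$. The quasi-projective manifold $X_\reg$ carries a complete K\"ahler metric, so H\"ormander's estimate holds on it \cite{Dem}. Tian's peak sections \cite{Ti} then give $\beta_k\to(2\pi)^{-n}$ locally uniformly on $X_\reg$. By \eqref{flow},
$$b_k=(\beta_k\circ\Phi_{-1/k})\exp\Big(f\circ\Phi_{-1/k}-f-k\int_{-1/k}^0\theta_\xi\circ\Phi_s\,ds\Big).$$
Hence $b_k\to(2\pi)^{-n}e^{-\theta_\xi}$, and $b_k\leq Ce^{-f/3}$ by \eqref{growth}. Dominated convergence proves the first claim. Finally, \eqref{fut} follows from \eqref{toeplitz} and $\int\theta_V\,d\nu=0$.
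\end{proof}

\begin{lemma}\label{countable}
The set $\Sigma$ of all weights occurring in $\cA(X)$, as $X$ ranges over all limit shrinkers, is countable.
\end{lemma}

\begin{proof}
Grade $\cA(X)$ by $k$ and by the characters $\alpha$ of $\mathbb T$. By finite generation, only countably many functions $(k,\alpha)\mapsto\dim\cA_{k,\alpha}$ occur. It suffices to show that this function determines $\xi\in\operatorname{Lie}\mathbb T$. If $\xi$ and $\xi'$ both occur, then \eqref{fut} gives
$$k^{-n}\sum_\alpha\dim\cA_{k,\alpha}\,\langle\alpha/k,\xi-\xi'\rangle\big(e^{-\langle\alpha,\xi'\rangle/k}-e^{-\langle\alpha,\xi\rangle/k}\big)\to0,$$
and every term is non-negative. Suppose that $\xi\neq\xi'$, and choose a weight vector $\sigma$ whose character does not annihilate $\xi-\xi'$. For divisible $k$ there are $ck^n$ independent weight vectors in $\cA_k$ with $|\alpha|\leq Ck$. Either these or their products with $\sigma^k$ contribute a definite amount to the corresponding sum, a contradiction.
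\end{proof}

We also need an obstruction. It is a non-compact form of the barycenter inequality for solitons with symmetry; compare \cite{Del}.

\begin{lemma}\label{su2}
Suppose that $X$ is smooth and that $SU(2)$ acts non-trivially by holomorphic isometries preserving $f$. Let $\mathsf l$ be the operator equal to $l$ on every irreducible subrepresentation of dimension $l+1$. Then $\liminf_k\langle\mathsf l/k\rangle_k\geq2e^{n+\cN(X)}$.
\end{lemma}

\begin{proof}
The action is generated by fields $V_1,V_2,V_3$ with real potentials $\mu_a=\theta_{V_a}$ and $[V_1,V_2]=\pm2\ii V_3$ cyclically. On the representation of dimension $l+1$, the operator $\sum\zeta_a\cL_{V_a}$ has norm $l|\zeta|$ for $\zeta\in\mathbb R^3$. Since $\theta_{[V_1,V_2]}=V_1\mu_2-V_2\mu_1$, we have $|\mu_3|\leq|V_1||V_2|$.

Put $N=(|\mu|^2+\epsilon)^{1/2}$ and $V=\sum(\mu_a/N)V_a$. At a given point, rotate so that $\mu_1=\mu_2=0$ there. Then
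$$\dv_fV\geq\frac{-|\mu|^2+|V_1|^2+|V_2|^2}{N}\geq\frac{-|\mu|^2+2|\mu|}{N}.$$
Integrating and letting $\epsilon\to0$ gives $\int|\mu|\,d\nu\geq2$.

Next let $\rho=\sum|\sigma_j|_h^2$, summed over an orthonormal basis of one irreducible subrepresentation. Diagonalizing $\sum\mu_a\cL_{V_a}$ at each point gives $V(\rho)\leq(l-k|\mu|^2/N)\rho$. Hence
$$\int\big(k|\mu|^2/N-\dv_fV\big)\rho\,e^{-f}dg\leq l\int\rho\,e^{-f}dg.$$
Sum these inequalities with the factors $k^{-n-1}e^{-\lambda/k}$. Let $k\to\infty$ using Proposition \ref{futaki}, and then let $\epsilon\to0$.
\end{proof}

\section{Degeneration of the anticanonical ring}

\subsection{Approximation of sections}
\begin{lemma}\label{gradient}
Let $H$ be holomorphic on $U$ with $\int_U|H|^2e^{-u_{-1}}dg_{-1}\leq1$, and suppose that $U\supseteq B_{-2}(x,\rho+C)$. Then $|H|^2e^{-u_{-1}}$ and its gradient are bounded by $C(\rho)$ on $B_{-1}(x,\rho)$.
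\end{lemma}

\begin{proof}
We work on $[-2,-1]$, where $R$ and $\partial_tu$ are bounded. Put $\phi=|H|^2e^{-u}$. Since $\Delta\phi\geq-C\phi$, Moser iteration at time $-2$ bounds $\phi$ on the support of the cutoff $\eta$ from Lemma \ref{basic}(iii). After scaling $H$, we may assume that $\phi\leq1$ there.

Away from the zeros of $H$, the function $\psi=\log\phi$ satisfies $\square\psi=n$ and $\psi_{j\bar k}=|t|R_{j\bar k}-g_{j\bar k}$. Define
$$Q=\phi|\partial\psi|^2,\qquad P=\phi|\psi_{jk}+\psi_j\psi_k|^2+\phi|\psi_{j\bar k}|^2,$$
both of which extend smoothly across the zeros. Direct computation gives
$$\square\phi=n\phi-Q,\qquad\square Q=nQ-P-2\phi\,\psi_{j\bar k}\psi^j\psi^{\bar k},\qquad|\partial\phi|^2=\phi Q,\qquad|\partial Q|^2\leq2PQ.$$
Thus $2|\partial\phi||\partial Q|\leq\frac12Q^2+4P$, and
$$\square\big((4+\phi)Q\big)\leq-\tfrac12Q^2+C(1+|\Ric|)Q\leq-\tfrac14Q^2+C(1+|\Ric|^2).$$
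As $\square R=|\Ric|^2$ and $R$ is bounded, $G=(4+\phi)Q+C_1(C_2-R)$ is positive and satisfies $\square G\leq-cG^2+C$ for suitable $C_1,C_2$. The maximum principle applied to $(t+2)\eta^2G$ bounds $Q$ at time $-1$.
\end{proof}

\begin{prop}\label{approx}
Let $M_i$ be a pinched sequence with limit $X$. Every $\sigma\in\cA_k(X)$ is the smooth limit on $X_\reg$ of holomorphic sections $\sigma_i$ of $-kK_{M_i}$. These are defined on balls $B_{-1}(x_i,\rho_i)$ with $\rho_i\to\infty$, and are uniformly bounded on balls of fixed radius. If $k=0$, then $\sigma_i$ is constant along the fibers of $\pi$, and $|\sigma_i|\to|\sigma|$ uniformly on bounded sets.
\end{prop}

\begin{proof}
We work at time $-1$, and identify compact subsets of $X_\reg$ with subsets of $M_i$. Let $d^c_i=\ii(\bar\partial_i-\partial_i)$. The real one-forms $d_i^c(u_i-f)$ have exterior derivative tending smoothly to zero. By \eqref{b1}, on an exhaustion of $X_\reg$ they equal $d\beta_i+o(1)$ for real functions $\beta_i$. So $G_i=\exp\frac12(u_i-f+\ii\beta_i)$ satisfies
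$$|G_i|^2e^{-u_i}=e^{-f},\qquad G_i^{-1}\bar\partial_iG_i\to0.$$
Write $-kK=K+(k+1)(-K)$, and give $-K$ the metric $e^{-u_i}\det g_i$, whose curvature is $\omega_i$. H\"ormander's estimate holds on $U_i$ \cite{Dem} for the norm $\int|\cdot|^2_{g_i}e^{-(k+1)u_i}dg_i$. Apply it to $\chi_iG_i^{k+1}\sigma$, where the cutoffs $\chi_i$ exhaust $X_\reg$ slowly. We obtain holomorphic sections $\tilde\sigma_i$ on $U_i$, of bounded norm, with $\tilde\sigma_i/G_i^{k+1}\to\sigma$ on $X_\reg$. By Moser iteration, $|\tilde\sigma_i|^2e^{-(k+1)u_i}$ is uniformly bounded on balls of fixed radius.

Let $\gamma_i$ be the function obtained in this way from $\sigma=1$. Then $|\gamma_i|^2e^{-u_i}\to e^{-f}$ on $X_\reg$. By Lemma \ref{gradient} this convergence is uniform on bounded sets, so $|\gamma_i|^2e^{-u_i}$ is bounded below on them. Set $\sigma_i=\tilde\sigma_i/\gamma_i^{k+1}$. When $k=0$, the numerator and denominator are holomorphic functions on $U_i$. They are therefore constant on fibers, and Lemma \ref{gradient} applies to both.
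\end{proof}

The next bound is proved for $\widetilde M$ in \cite[Theorem 1.1]{JS2}. We need it for shrinker flows as well.

\begin{lemma}\label{fiber}
In any based flow, $d_t(x,z)\leq D\sqrt{|t|}$ for all $z\in F$ and all $t$.
\end{lemma}

\begin{proof}
Take a tangent flow $X$. Generators $H_a$ of $\cA_0(X)$ define a proper map, so $\sum|H_a|^2$ is large on a large distance sphere. Their approximations are constant on the connected set $F$. Hence $F\subseteq B_{t_i}(x,C\sqrt{|t_i|})$ for a sequence $t_i\to0$. Now apply Lemma \ref{basic}(ii).
\end{proof}

\subsection{The filtration}
By Lemma \ref{basic} and $|\partial f|^2=f+O(1)$, there is a constant $a_0$ such that, on every limit shrinker, $f<a_0-1$ on the ball of radius $D+3$ about the base point, and $|\partial f|\geq1$ on $\{f\geq a_0\}$. For a based flow and a holomorphic section $\sigma$ of $-kK$, define
$$\Omega_\tau=\{f_{-\tau}<a_0\}\cup B_{-\tau}\big(x,(D+2)\sqrt\tau\big),\qquad I_\sigma(\tau)=\tau^{-n}\int_{\Omega_\tau}|\sigma|^2_{g_{-\tau}/\tau}\,dg_{-\tau}.$$
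By Lemmas \ref{basic}(ii), \ref{basic}(iv) and \ref{fiber}, the sets $\Omega_\tau$ form a neighborhood basis of $F$. Moreover there is a uniform $L>1$ such that $\Omega_{\tau'}\subseteq B_{-\tau}(x,(D+1)\sqrt\tau)$ whenever $\tau'\leq\tau/L$. Moser iteration and the bound on $R$ give
\begin{equation}\label{sup}
\sup_{\Omega_{\tau'}}|\sigma|^2_{g_{-\tau'}/\tau'}\leq C(k,\tau/\tau')\,I_\sigma(\tau)\qquad(\tau'\leq\tau/L).
\end{equation}

Along a pinched sequence, suppose that $I_{\sigma_i}(1)$ is bounded. A subsequence of $\sigma_i$ converges to a section $\sigma$ on $\{f<a_0\}\cap X_\reg$, with $I_\sigma(1)\leq\liminf I_{\sigma_i}(1)$. By \eqref{sup} and Lemma \ref{basic}(i), no mass is lost at the singular set at smaller scales. So $I_{\sigma_i}(L^{-j})\to I_\sigma(L^{-j})$ for $j\geq1$. Decompose $\sigma$ under $\mathbb T$, and extend each component to $X_\reg$ using $\Phi_s$. This gives an orthogonal expansion $\sigma=\sum\sigma_\mu$ with $\sigma_\mu\in\cA_{k,\mu}(X)$, and
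\begin{equation}\label{expand}
I_\sigma(\tau)=\sum_\mu\tau^\mu I_{\sigma_\mu}(1)\qquad(\tau\leq1).
\end{equation}

Fix $k$ and $\lambda\notin\Sigma$. On $L^2$ holomorphic sections over $\Omega_{L^{-j}}$, consider the Hermitian form
$$\cQ_j(\sigma)=I_\sigma(L^{-j-1})-L^{-\lambda}I_\sigma(L^{-j}).$$
Let $n_j$ be the largest dimension of a subspace on which $\cQ_j$ is positive definite.

\begin{lemma}\label{threecircle}
Let $M_i$ be a pinched sequence with limit $X$. There is $\epsilon>0$ such that the following hold on $M_i$, for all large $i$ and all $j\geq0$.
\begin{enumerate}
\item If $\cQ_j(\sigma)\geq0$, then $I_\sigma(L^{-j-2})\geq(1+\epsilon)L^{-\lambda}I_\sigma(L^{-j-1})$.
\item $n_j=\sum_{\mu<\lambda}\dim\cA_{k,\mu}(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (i) fails. Dilate by $L^{j_i}$, normalize $I_{\sigma_i}(L^{-1})=1$, and pass to a limit. On some limit shrinker we obtain $\sigma$ with $I_\sigma(1)\leq L^\lambda$, $I_\sigma(L^{-1})=1$ and $I_\sigma(L^{-2})\leq L^{-\lambda}$. By \eqref{expand},
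$$\sum_\mu L^{-\mu}I_{\sigma_\mu}(1)\big(L^{\mu-\lambda}+L^{\lambda-\mu}-2\big)\leq0.$$
This is impossible, since $\lambda\notin\Sigma$.

We first prove (ii) for $j=0$. Proposition \ref{approx} and \eqref{expand} give the lower bound on $n_0$. Conversely, take subspaces of a fixed dimension on which $\cQ_0>0$, with bases that are orthonormal for $I(L^{-1})$. They subconverge to a space of the same dimension on which $\cQ_0\geq0$. By \eqref{expand}, this space projects injectively to the weights below $\lambda$.

Now suppose that $n_{j_i}\neq n_{j_i+1}$ on $M_i$ for infinitely many $i$. The dilations by $L^{j_i}$ and by $L^{j_i+1}$ subconverge to the same shrinker. This contradicts the case $j=0$.
\end{proof}

Consider a single based flow, and let $\cA_k$ be the space of germs along $F$ of holomorphic sections of $-kK_M$. For each $\lambda\notin\Sigma$, Lemma \ref{threecircle} applies to this flow for all large $j$. So either $\cQ_j(\sigma)\leq0$ for all large $j$, or $\cQ_j(\sigma)>0$ for all large $j$. The complement of $\Sigma$ is dense by Lemma \ref{countable}. With \eqref{sup}, it follows that the limit
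$$v(\sigma)=\lim_{\tau\to0}\frac{\log I_\sigma(\tau)}{\log\tau}$$
exists, possibly infinite, and that $v(\sigma\sigma')\geq v(\sigma)+v(\sigma')$. Put
$$\cF^\lambda=\{v\geq\lambda\},\qquad W_{k,\lambda}=\cF^\lambda\cA_k/\cF^{>\lambda}\cA_k,\qquad W=\bigoplus_{k,\lambda}W_{k,\lambda}.$$
The bigraded algebra $W$ is unchanged by dilations. For $\lambda\notin\Sigma$, and for $j$ in the range where Lemma \ref{threecircle} holds, we have
\begin{equation}\label{char}
\sigma\in\cF^\lambda\iff\cQ_j(\sigma)\leq0\text{ whenever it is defined},\qquad\dim\cA_k/\cF^\lambda=n_j.
\end{equation}
The equivalence follows from Lemma \ref{threecircle}(i). It shows that a subspace on which $\cQ_j>0$ injects into $\cA_k/\cF^\lambda$. Conversely, on a finite dimensional subspace meeting $\cF^\lambda$ trivially, compactness of the unit sphere gives $\cQ_j>0$ for large $j$. This proves the dimension formula.

\begin{prop}\label{degeneration}
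Let $M_i$ be a pinched sequence with limit $X$, and suppose that the bigraded algebras of all the $M_i$ are isomorphic to one algebra $W$. Then $\dim W_{k,\lambda}=\dim\cA_{k,\lambda}(X)$. For every $\Lambda$, there are bigraded linear isomorphisms $W_{\leq\Lambda}\to\cA(X)_{\leq\Lambda}$ that carry the multiplication of $W$ to a sequence of products $m_i$ converging to the multiplication $m_\infty$ of $\cA(X)$. Here products of degree above $\Lambda$ are set to zero. In particular, $W$ is a finitely generated domain.
\end{prop}

\begin{proof}
The dimensions agree by Lemma \ref{threecircle}(ii) and \eqref{char}. Fix $k$ and $\lambda\notin\Sigma$. Let $(e_a)$ be a basis of $\bigoplus_{\mu<\lambda}\cA_{k,\mu}(X)$ with weights $\lambda_a$, and let $e_a^i$ be given by Proposition \ref{approx}. For large $i$ we have $\cQ_0>0$ on their span, so they form a basis of $\cA_k/\cF^\lambda$.

Suppose that $\sigma_i\to\sigma$ with $I_{\sigma_i}(1)$ bounded. We claim that the coordinates $c^i_a$ of $\sigma_i$ in this basis converge to those of $\sigma$. Indeed, the sections
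$$\Big(\sigma_i-\sum c_a^ie_a^i\Big)\Big/\max(1,|c^i|)$$
lie in $\cF^\lambda$, so they satisfy $\cQ_j\leq0$ for all $j$. By \eqref{expand}, any limit of them has no component of weight below $\lambda$. This forces $c^i$ to be bounded and to have the asserted limit.

Apply the claim to $e_a^i$, with $\lambda$ replaced by a number just below $\lambda_a$. After adding a vanishingly small combination of the $e_b^i$ of lower weight, we may assume that $e_a^i\in\cF^{\lambda_a}$. The classes of the $e_a^i$ then form bases of the spaces $W_{k,\mu}$. Applied to the products $e_a^ie_b^i$, the claim shows that the structure constants converge.

Finally, consider a fixed finite range of degrees. Having no homogeneous zero divisors in this range is an open condition on the multiplication. So is being generated, in this range, by the elements of degree at most $\Lambda_0$. Hence both properties pass from $\cA(X)$ to $W$.
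\end{proof}

\section{Classification of tangent flows}

\subsection{Persistence of symmetry}
Suppose that the fiber of a based flow has a model germ $Z$. Let $\mathfrak g$ be the Lie algebra of the torus if $Z$ is toric. If $Z=Z_n$, let $\mathfrak g=\mathfrak{so}_n(\C)\oplus\C e$, where $e=3\sum z_a\partial_{z_a}+2w\partial_w$. The algebra $\mathfrak g$ acts by Lie derivatives on the ring of algebraic sections
$$S=\bigoplus_kH^0(Z,-kK_Z)\subseteq\bigoplus_k\cA_k.$$
This ring is a finitely generated, positively graded domain of dimension $n+1$. Its maximal homogeneous ideal $\mathfrak M$ is preserved by $\mathfrak g$. Each $\cA_k/\cF^\lambda$ is a module of finite length over the local ring $\cA_0$, so $S_k$ surjects onto it. Hence $W$ is also the associated graded algebra of $S$.

\begin{prop}\label{invariant}
The function $v$ is finite on $S_k\setminus\{0\}$, and $\mathfrak g$ preserves the filtration of $S$.
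\end{prop}

\begin{proof}
Let $X$ be a tangent flow, and let $\mathcal G^\Lambda\subseteq S$ be the ideal of elements with $v+\kappa k\geq\Lambda$. We have $\mathfrak M^N\subseteq\mathcal G^{cN}$ for some $c>0$. Proposition \ref{degeneration} gives $\dim S/\mathcal G^\Lambda\geq c\Lambda^{n+1}$. Let $\mathfrak p$ be the intersection of the extensions of the $\mathcal G^\Lambda$ to the completion $\hat S$. The two bounds show that $\hat S/\mathfrak p$ has dimension $n+1$. As $\hat S$ is a domain, $\mathfrak p=0$, and so $v$ is finite. By Chevalley's lemma, each $\mathfrak M^N$ contains some $\mathcal G^\Lambda$.

Let $V\in\mathfrak g$. Choose $e_a\in S$ lifting homogeneous generators of $W$, and put $\delta=\min_a(v(\cL_Ve_a)-v(e_a))$. Modulo an arbitrarily high power of $\mathfrak M$, any $\sigma\in S_k$ is a sum of monomials in the $e_a$ of weight at least $v(\sigma)$. Hence $v(\cL_V\sigma)\geq v(\sigma)+\delta$.

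Suppose that $\delta<0$. Then $\cL_V$ induces a non-zero derivation of $W$ of weight $\delta$. It vanishes on $W_{0,-\delta}$, because $V$ preserves the ideal of functions vanishing on $F$. Choose $\Lambda>-\delta$ larger than the degrees of the generators of $W$, and of the generators and relations of $\cA(X)$. Transport the derivation to $\cA(X)_{\leq\Lambda}$ by Proposition \ref{degeneration}, normalize it to have norm one, and pass to a limit. The limit satisfies the Leibniz rule in degrees at most $\Lambda$. It therefore extends to a non-zero derivation of $\cA(X)$ of weight $\delta$ that vanishes on $\cA_{0,-\delta}(X)$. This contradicts Lemma \ref{derivations} and Proposition \ref{matsushima}(i).
\end{proof}

Thus $\mathfrak g$ acts on $W$ by bigraded derivations.

\begin{lemma}\label{slice}
In the setting of Proposition \ref{degeneration}, suppose that the $M_i$ have a model germ $Z$. For every large $\Lambda$, the algebra $\mathfrak g$ acts on $\cA(X)$ by bigraded derivations, in such a way that $\cA(X)_{\leq\Lambda}\cong W_{\leq\Lambda}$ as bigraded $\mathfrak g$-modules.
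\end{lemma}

\begin{proof}
Let $G$ be the group of bigraded linear automorphisms of $\cA(X)_{\leq\Lambda}$. It acts linearly on the space of bigraded products. Take $\Lambda$ above the degrees of the generators and relations of $\cA(X)$. Then the stabilizer $\mathfrak h\subseteq\operatorname{Lie}G$ of $m_\infty$ is the algebra of bigraded derivations of $\cA(X)$. By Lemma \ref{derivations} it is closed under adjoints. Hence the orthogonal complement $N$ of $(\operatorname{Lie}G)\cdot m_\infty$ is $\mathfrak h$-invariant.

By the inverse function theorem, for large $i$ the product $m_i$ is $G$-conjugate to $m_\infty+p_i$, where $p_i\in N$ and $p_i\to0$. Let $B=B'+B''$ annihilate $m_\infty+p_i$, with $B'\in\mathfrak h$ and $B''\perp\mathfrak h$. Projecting orthogonally to $(\operatorname{Lie}G)\cdot m_\infty$ gives
$$c|B''|\leq|B''m_\infty|\leq C|B''||p_i|.$$
So $B''=0$ for large $i$. The stabilizer of $m_i$, which contains the image of $\mathfrak g$, is therefore conjugate to a subalgebra of $\mathfrak h$.
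\end{proof}

\subsection{Identification of the limit}
\begin{theorem}\label{tangent}
Let $M_i$ be a pinched sequence with limit $X$, and suppose that the base points all have germ $Z$.
\begin{enumerate}
\item If $Z$ is a toric model or $Z_3$, then $X$ is smooth and biholomorphic to $Z$. The number $\Theta_i=\cN(X)=:\Theta(Z)$ depends only on $Z$.
\item If $Z=Z_4$ and $X$ is a tangent flow, then $X$ is biholomorphic to $Z_4^0$.
\end{enumerate}
\end{theorem}

\begin{proof}
First let $X$ be a tangent flow, so that Proposition \ref{degeneration} applies. In case (i) we will see that $W\cong\cA(X)$, and that this bigraded algebra depends only on $Z$. By \eqref{fut}, so does the entropy. It follows that Proposition \ref{degeneration} applies to every pinched sequence with germ $Z$, and the same argument then treats the general case. Smoothness of the metric follows from Theorem \ref{limit}(i). Throughout, we use Lemma \ref{slice} with $\Lambda$ much larger than the degrees of the generators of $W$ and of $\cA(X)$.

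\medskip\noindent\textbf{Case 1: $Z$ is toric.}
Here $S=\C[\Gamma]$, where $\Gamma\subseteq\mathbb Z^{n+1}$ is the semigroup of lattice points in the closed cone over the anticanonical polyhedron $P$. By Proposition \ref{invariant}, the filtration is spanned by monomials. As $W$ is a domain, $v$ is additive on $\Gamma$, and so $W\cong\C[\Gamma]$.

By Lemma \ref{slice}, $\cA(X)$ is graded by $\mathbb Z^{n+1}$. Its semigroup of degrees is generated in degree at most $\Lambda$, and so equals $\Gamma$. A finitely generated domain of dimension $n+1$, graded by a semigroup of rank $n+1$, has one-dimensional homogeneous pieces and is the semigroup algebra. Thus $\cA(X)\cong W$ and $X\cong Z$, with $\xi\in\mathfrak g$. Equation \eqref{fut} becomes $\int_Pp\,e^{-\langle\xi,p\rangle}dp=0$. This determines $\xi$ by strict convexity.

\medskip\noindent\textbf{Case 2: $Z=Z_n$.}
Write $q=\sum z_a^2$. Let $\mathcal H_l$ be the space of harmonic polynomials of degree $l$ in $z$, and let $\varpi$ be the residue form on $\{q+cw^3=0\}$. The exceptional divisor of $Z_n^c$ has discrepancy $n-2$. So the anticanonical ring of $Z_n^c$ is
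\begin{equation}\label{Sc}
S^c=\bigoplus_{l+j\geq(n-2)k}\mathcal H_l\,w^j\,\varpi^{-k}.
\end{equation}
For fixed $k$, the summands are pairwise non-isomorphic irreducible $\mathfrak g$-modules. Their highest weight vectors are $\zeta^lw^j\varpi^{-k}$, where $\zeta=z_1+\ii z_2$. By Proposition \ref{invariant}, $v$ is constant on each summand of $S=S^1$. Since $W$ is a domain, $v$ is linear in $(l,j,k)$. Put $a=v(z_1)>0$ and $b=v(w)>0$. The relation $q=-w^3$ gives
\begin{equation}\label{cone}
3b\geq2a.
\end{equation}

By Lemma \ref{slice}, $\cA(X)_{\leq\Lambda}$ is multiplicity free, with the same summands as $W_{\leq\Lambda}$. In particular, $\cA_0(X)$ contains elements $z_1,\dots,z_n$ of weight $a$ and an element $w$ of weight $b$. By multiplicity one they satisfy $q+cw^3=0$ for some $c\in\C$. They satisfy no further relation, since a further relation would force some $\zeta^lw^j$ to vanish.

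Let $\sigma\in\cA_1(X)$ span the summand with $(l,j,k)=(0,n-2,1)$. Sending $\varpi^{-1}$ to $\sigma/w^{n-2}$ embeds $S^c$ equivariantly in the fraction field of $\cA(X)$. Let $y\in\cA(X)$ be the highest weight vector of a summand $(l,j,k)$ that is among the generators of either ring. Multiplicity one shows that $w^{(n-2)k}y$ is a non-zero multiple of $\zeta^lw^j\sigma^k$. Hence $\cA(X)=S^c$, and
$$X\cong Z_n^c,\qquad\xi=a\sum z_i\partial_{z_i}+b\,w\partial_w.$$
If $c\neq0$, then $X\cong Z_n$ and $3b=2a$.

We have $\dim\mathcal H_l\sim c_nl^{n-2}$. So by \eqref{Sc}, the averages $\langle\cdot\rangle_k/\langle1\rangle_k$ of functions of $(r,s)=(l,j)/k$ converge to their expectations $\mathbb E$ for the probability density
$$\rho(r,s)=\mathrm{const}\cdot r^{n-2}e^{-ar-bs}\quad\text{on}\quad\{r,s\geq0,\ r+s\geq n-2\}.$$

\smallskip\noindent\emph{If $n=3$, then $c\neq0$.} Suppose that $c=0$. Then $\sum z_i\partial_{z_i}$ and $w\partial_w$ are vector fields of weight zero on $X$. They act on the summands of \eqref{Sc} by $l-k$ and $j-k$. So \eqref{fut} gives $\mathbb E[r]=\mathbb E[s]=1$. Write $[\phi]=\int_0^1(\phi\rho)(r,1-r)\,dr$. Integrating $\partial_r(r\rho)$, $\partial_s(s\rho)$ and $\partial_s\rho$ over the domain gives
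$$a=2+[r],\qquad b=1+[s],\qquad b>[1]=[r]+[s].$$
Thus $[r]<1$ and $a<3$. By \eqref{cone}, $a-b\leq a/3<1$. So $\rho(r,1-r)$, which is a multiple of $re^{-(a-b)r}$, is increasing on $[0,1]$. This gives $[r]>[s]$, and hence $a-b>1$, a contradiction.

Therefore $X\cong Z_3$ and $\xi$ is a multiple of $e$. The multiple is determined by \eqref{fut} and strict convexity. Since $3b=2a$, the filtration comes from a grading of $S$, and $W\cong\cA(X)$.

\smallskip\noindent\emph{If $n=4$, then $c=0$.} Suppose that $c\neq0$, so that $X$ is smooth and $\rho$ is a multiple of $r^2e^{-\beta(3r+2s)}$. The form $\varpi$ has weight $8$ under $e$, so \eqref{fut} gives $\mathbb E[3r+2s]=8$. Condition on $y=3r+2s$, and put $p=2s$. Without the constraint $r+s\geq2$, the density of $p$ on $[0,y]$ would be proportional to $(y-p)^2$, with mean $y/4$. The constraint reads $p\geq12-2y$, and so it removes only the smallest values of $p$. Hence $\mathbb E[p]>\mathbb E[y]/4=2$, and therefore $\mathbb E[r]<2$.

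On the other hand, under either factor $\mathfrak{su}_2\subseteq\mathfrak{so}_4$, the space $\mathcal H_l$ is a sum of irreducible representations of dimension $l+1$. The group of bigraded automorphisms of $\cA(X)$ is reductive, with the maximal compact subalgebra described after \eqref{toeplitz}. After conjugating within this group, we may assume that $SU(2)$ acts by isometries preserving $f$. Lemma \ref{su2} gives $\mathbb E[r]\geq2$, a contradiction.
\end{proof}

This proves Theorem \ref{thmC}(i).

\begin{proof}[Proof of Theorem \ref{thmB}]
Take the projective closure of $\{z_1^2+\dots+z_4^2+w^3=0\}$ and resolve its singularities at infinity. Call the result $Y$, and let $\pi:M\to Y$ be the blowup of the origin. Then $M$ is smooth and $-K_M$ is $\pi$-ample. So $\pi^*[\omega_Y]+2\pi Tc_1(M)$ is a K\"ahler class for small $T>0$. The flow from any metric in this class becomes singular at time $T$. It is non-collapsed, because its limiting class is $\pi^*[\omega_Y]$. The exceptional fiber has germ $Z_4$, so by Theorem \ref{tangent}(ii) the tangent flows there are singular. Hence the singularity is not of Type I. For $n>4$, take the product with a flat abelian variety.
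\end{proof}

The same construction with $n=3$ realizes the germ $Z_3$.

\section{The Type I bound}

\subsection{Germs of threefolds}
Let $Z_\flat$ be the blowup of $\operatorname{Bl}_0\C^3$ along the proper transform of a line through the origin. It is a toric model. Equivalently, it is the blowup of $\operatorname{Bl}_0\C^2\times\C$ along its central fiber. Its other non-trivial fibers have germ $\operatorname{Bl}_0\C^2\times\C$.

We use Mori's classification of extremal contractions \cite[Theorem 3.3 and Corollary 3.4]{Mo}, locally over $Y$; for the cone and contraction theorems in this analytic setting, see \cite{Na}. It states that a bimeromorphic extremal contraction of a smooth threefold is of one of two kinds. Either it is the blowup of a smooth threefold along a smooth curve, or it contracts a divisor to a point, with germ
\begin{equation}\label{points}
\cO_{\PP^2}(-1),\qquad\cO_{\PP^2}(-2),\qquad\cO_{\PP^1\times\PP^1}(-1,-1),\qquad\text{or}\qquad Z_3.
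\end{equation}
The following argument is in the style of Mori-Mukai \cite{MM}; compare also the list of fibers in \cite{AW}.

\begin{prop}\label{germs}
Let $\pi:M\to Y$ be a proper bimeromorphic map from a smooth threefold to a normal space, with $-K_M$ $\pi$-ample. Then every non-trivial germ is $\operatorname{Bl}_0\C^2\times\C$, one of \eqref{points}, $Z_\flat$, or the blowup of $\cO_{\PP^2}(-1)$ along a line in the zero section. All of these except $Z_3$ are toric.
\end{prop}

\begin{proof}
We work near a fiber $F$ and induct on the relative Picard number. Call a divisor \emph{special} if it is the central fiber of a germ in \eqref{points}. Call an extremal ray \emph{good} if no component of its exceptional locus is special. A good ray defines a blowup $M\to M'$ along a smooth curve $C$.

Suppose that $F$ contains a special divisor $E$. If $F=E$, we are done. Otherwise some curve in $F$ meets $E$ positively, and so some extremal ray does too. We claim that this ray is good. If not, its exceptional locus contains a special divisor $E'\neq E$ meeting $E$ in a curve $\gamma$. Then $E\cdot\gamma<0$, because $-E|_E$ is ample. But $E\cdot\gamma\geq0$, because effective Cartier divisors on $\PP^2$ and on irreducible quadrics are nef. This proves the claim. So we may assume in all cases that there is a good ray.

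Next we show that $-K_{M'}$ is relatively ample. It is positive on every contracted curve not contained in $C$. Let $C_0$ be a compact component of $C$, of genus $g$, with exceptional divisor $E_0$. Then
$$0<K_M^2\cdot E_0=-K_{M'}\cdot C_0+2-2g.$$
If $-K_{M'}\cdot C_0\leq0$, then $g=0$, and the normal bundle is $\cO(a)\oplus\cO(b)$ with $a\geq b$ and $a+b\leq-2$. The minimal section of $E_0$ has anticanonical degree $b+2>0$, so $a=b=-1$. Then $E_0$ is special, by Grauert's linearization theorem, contrary to our choice of ray. The relative cone of curves of $M'$ is generated by finitely many curves, so $-K_{M'}$ is relatively ample. By induction, the germ of $M'$ is trivial or is in the list.

Let $F'$ be the fiber of $M'$. Since $-K_M$ is relatively ample, a smooth curve $\gamma\subseteq F'$ that is not contained in $C$ meets $C$ in a scheme of length less than $-K_{M'}\cdot\gamma$. There are four cases.
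\begin{enumerate}
\item If $M'$ is trivial, then $M$ is $\operatorname{Bl}_0\C^2\times\C$.
\item If $M'=\operatorname{Bl}_0\C^2\times\C$, then $F'$ has degree one. So $C=F'$ and $M=Z_\flat$.
\item If $M'=\cO_{\PP^2}(-1)$, then lines in $F'$ have degree two. So $C$ is either a line in $F'$, or meets $F'$ transversely at one point. These give the last two germs in the list.
\item In all other cases, $F'$ is a surface in which any two points are joined by a chain of smooth curves of degree one. As $C$ meets $F'$, it would contain $F'$, which is absurd.\qedhere
\end{enumerate}
\end{proof}

\subsection{From tangent flows to curvature bounds}
Call a non-trivial germ \emph{uniform} if it is $Z_3$, or if it has the form $Z'\times\C^d$ from Theorem \ref{thmC}(ii). Near a fiber with a uniform germ, all exceptional points have that same germ. In Proposition \ref{germs}, every germ other than $Z_\flat$ is uniform. Theorems \ref{thmA} and \ref{thmC}(ii) therefore both follow from the next result.

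\begin{theorem}\label{typeI}
If $\pi$ is bimeromorphic and every germ of $\widetilde M$ is trivial, uniform, or $Z_\flat$, then the singularity is of Type I.
\end{theorem}

Assume these hypotheses from now on. Only finitely many germs occur on $\widetilde M$. By Theorems \ref{limit} and \ref{tangent}, $\Theta(Z)=0$ for the trivial germ and $\Theta(Z)<0$ for the others.

\begin{lemma}\label{exceptional}
Let $M_i$ be a pinched sequence of dilations of $\widetilde M$, whose base points have a non-trivial germ $Z$. Let $X\cong Z$ be the limit. Then the limiting base point lies in the central fiber, and every non-trivial fiber of $X$ contains a limit of exceptional points of $M_i$.
\end{lemma}

\begin{proof}
At the limiting base point $x_\infty$ we have $f_t(x_\infty)<a_0$ for all $t$. So the forward $\Phi_s$-orbit of $x_\infty$ is bounded, and all functions of positive weight vanish at $x_\infty$. This is the first claim.

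Let $\mathcal E_i\subseteq M_i$ and $\mathcal E\subseteq X$ be the exceptional sets. At points of $\mathcal E_i$ we have $\cN(\tau)\leq\Theta\leq-c$ for all $\tau$. This inequality passes to smooth limits, so by Theorem \ref{tangent} limits of points of $\mathcal E_i$ lie in $\mathcal E$.

There are functions $H=(H_1,\dots,H_d)$ in $\cA_0(X)$ such that $H:\mathcal E\to\C^d$ is proper and its fibers are the non-trivial fibers of $X$. For $Z_\flat$ we have $d=1$. If $d=0$ we are done. Otherwise, let $H^i$ approximate $H$ as in Proposition \ref{approx}. Fix $\rho>0$, and a bounded open set $B$ containing $\mathcal E\cap\{|H|\leq\rho+1\}$. For large $i$, the map
$$H^i:\mathcal E_i\cap B\cap\{|H^i|<\rho\}\longrightarrow\{y\in\C^d:|y|<\rho\}$$
is proper. Its fibers are compact analytic subsets of $U_i$, so $\pi$ maps them to finite sets. Also $H^i$ is constant on the fibers of $\pi$, and $\pi(\mathcal E_i)$ has dimension $d$ at $\pi(x_i)$. By Remmert's theorem, the image of $H^i$ is an analytic set of dimension $d$. It is therefore the whole ball, and the lemma follows.
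\end{proof}

\begin{proof}[Proof of Theorem \ref{typeI}]
A \emph{bad sequence} consists of dilations $M_i$ of $\widetilde M$, points $x_i\in M_i$, and times $t_i\to0$, with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $|t_i||\Rm|(x_i,t_i)\to\infty$.
\item $(M_i,x_i)$ converges smoothly at negative times to a based flow $(M_\infty,x_\infty)$, whose germ $Z$ is trivial, uniform, or $Z_\flat$.
\item If $Z$ is non-trivial, then some points of $M_i$ with germ $Z$ converge to a point in the fiber of $x_\infty$. If $Z$ is uniform, then for large $i$ all exceptional points of $M_i$ in a fixed neighborhood of that fiber have germ $Z$.
\end{enumerate}
If the theorem fails, then there is a bad sequence with $M_i=M_\infty=\widetilde M$. We show that $Z$ cannot be trivial, that a bad sequence with $Z$ uniform produces one with $Z$ trivial, and that a bad sequence with $Z=Z_\flat$ produces one with $Z$ trivial or uniform.

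Suppose that $Z$ is trivial. For all $A,\tau>0$, monotonicity gives
$$\liminf_i\cN_{x_i}(A|t_i|)\geq\lim_i\cN_{x_i}(\tau)=\cN_{x_\infty}(\tau).$$
The right side tends to $\Theta(Z)=0$ as $\tau\to0$. So the dilations of $(M_i,x_i)$ by $|t_i|^{-1}$ are pinched, and they converge smoothly to Euclidean space. This contradicts (a).

Now let $Z$ be non-trivial, and let $\mathcal Z_i\subseteq M_i$ be the set of points with germ $Z$. Consider the radii $r\geq\sqrt{|t_i|}$ for which
\begin{equation}\label{scale}
d_{-r^2}(x_i,\mathcal Z_i)<(D+1)r.
\end{equation}
Choose such a radius $r_i$ that is less than twice their infimum, and choose $z_i\in\mathcal Z_i$ realizing \eqref{scale}. By (c) and Lemma \ref{fiber}, $r_i\to0$. By Lemma \ref{basic}(ii), a subsequence of $z_i$ converges to a point $z_\infty$ with $d_t(x_\infty,z_\infty)\leq D\sqrt{|t|}$ for all $t$. By Lemma \ref{basic}(iv), $z_\infty$ lies in the fiber of $x_\infty$. Theorem \ref{tangent}(i) now gives, for every $A$,
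$$\liminf_i\cN_{z_i}(Ar_i^2)\geq\lim_{\tau\to0}\cN_{z_\infty}(\tau)=\Theta(Z)=\Theta_{z_i}.$$
So the dilations of $(M_i,z_i)$ by $r_i^{-2}$ are pinched. By Theorem \ref{tangent}(i), they subconverge smoothly to a shrinker $X\cong Z$. By \eqref{scale}, we may assume that $x_i$ converges to a point $x'\in X$. Smooth convergence and (a) force $t_i/r_i^2\to0$.

We claim that $x'$ does not have germ $Z$. Suppose that it does. Then some points of $\mathcal Z_i$ converge to a point in the fiber of $x'$. For uniform $Z$ this follows from Lemma \ref{exceptional} and (c). For $Z=Z_\flat$ the fiber of $x'$ is central, and the points $z_i$ will do. By Lemma \ref{fiber}, applied to $X$ at time $-\frac14$, inequality \eqref{scale} then holds with $r=r_i/2$ for large $i$. This contradicts the choice of $r_i$.

If $Z$ is uniform, it follows that $x'$ has trivial germ. The dilated flows, with the points $x_i$ and times $t_i/r_i^2$, form a new bad sequence. If $Z=Z_\flat$, then the germ of $x'$ is trivial or $\operatorname{Bl}_0\C^2\times\C$, and in the second case we must check (c). Lemma \ref{exceptional} provides exceptional points converging to the fiber of $x'$. The fiber through $z_i$ converges into the central fiber of $X$. So the exceptional points near the fiber of $x'$ lie in $\widetilde M$ close to a fiber with germ $Z_\flat$, but not on it. They therefore have germ $\operatorname{Bl}_0\C^2\times\C$, and (c) holds.

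After at most two steps we reach a bad sequence with trivial germ, which is impossible. This proves Theorem \ref{typeI}, and with it Theorems \ref{thmA} and \ref{thmC}(ii).
\end{proof}

\end{document}
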